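\documentclass[letterpaper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\E}{\mathsf{E}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

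\begin{document}

\title[Differential equations and infinitesimal variations]{Differential equations and infinitesimal variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every algebraic system of partial differential equations can be encoded in the third-order jets of period maps, for any period domain of weight at least two with large enough Hodge numbers. Consequently, a formal variation of Hodge structure need not be approximable by convergent ones, and no algorithm decides which infinitesimal variations are integrable.
\end{abstract}

\maketitle

\section{Introduction}

The period map of a polarized variation of Hodge structure satisfies a system of differential equations, Griffiths' transversality. Its first-order jet is an infinitesimal variation in the sense of Carlson, Green, Griffiths and Harris \cite{CGGH}, and amounts to a commuting family of endomorphisms of Hodge type $(-1,1)$. At this order there is no integrability problem, since the exponential of such a family is a period map. Much is known about particular classes of solutions. Those of maximal dimension were studied by Carlson, Kasparian and Toledo \cite{CKT} and by Mayer \cite{Ma}, and Schubert varieties by Robles \cite{Ro}. In weight two, Carlson and Toledo \cite{CT} constructed infinite-dimensional families of solutions tangent to a generic integral element. The equations have been examined as an exterior differential system in \cite{CGG}.

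Beyond the first order, one would like to know which jets come from variations of Hodge structure. Does a jet with no formal obstruction come from a convergent variation? Is it enough to check finitely many obstructions? For analytic equations without derivatives, formal solutions are approximated by convergent ones, by Artin's theorem \cite{Ar}. For differential equations, the Cartan--K\"ahler theorem and Malgrange's generic involutivity theorem \cite{BCG,Mal} give positive answers at generic jets. At special jets an arbitrary system can behave very badly, as Denef and Lipshitz showed \cite{DL}. Griffiths' system, however, is homogeneous, and it has no coefficients that one could adjust: it is determined by the Hodge numbers. To our knowledge both questions have been open for it.

In this paper we answer them in the negative, in every weight $k\geq 2$ and for all sufficiently large Hodge numbers. Given an algebraic system of partial differential equations, we attach to each initial jet a third-order jet of a period map. The first extends to a formal, or to a convergent, solution exactly when the second does. It follows that there are formal variations whose third-order jet belongs to no convergent variation. It follows as well that, in a fixed period domain, the obstructions have unbounded order, integrability is undecidable, and the integrable jets form a set which is not definable in any o-minimal structure.

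The result is in the spirit of Vakil's ``Murphy's law'' \cite{Va} and, as in Jelisiejew's work on Hilbert schemes \cite{Je}, the given problem appears as a retract of the geometric one. The difficulty is that a period map with a prescribed jet has no apparent reason to respect the linear relations which encode the equations. We impose them by adding commuting directions whose tableau, in the sense of \cite{BCG}, is of finite type. Throughout, we describe a period map by its component of degree $-1$, as is done for degenerating variations by Cattani and Kaplan \cite{CK} and by Cattani and Fernandez \cite[\S2]{CF}.

We proceed as follows. In \S\ref{sec:prelim} we recall this description and define infinitesimal variations of higher order. Section~\ref{sec:bilinear} puts differential equations in a bilinear normal form. In \S\ref{sec:rigid} we construct the commuting directions and prove their rigidity, Proposition~\ref{prop:rigid}. The main result, Theorem~\ref{th:main}, is proved in \S\ref{sec:univ}, and its consequences are drawn in \S\ref{sec:appl}.

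The restriction on the weight is necessary, because in weight one there are no equations. Since jets of order one are always integrable, the only order left undecided by our results is two. We have not tried to minimize the Hodge numbers.

\section{Preliminaries on period maps}\label{sec:prelim}

We fix notation, and refer to \cite{CGG,CK} for background.

Let $D$ be a classifying space of polarized Hodge structures of weight $k$, with Hodge numbers $h^{p,q}$, and let $\check D$ be its compact dual. Choose $F_0\in D$. Let $H=\bigoplus H^{p,q}$ be the corresponding decomposition of the underlying complex vector space, and $Q$ the polarization. The Lie algebra $\fg$ of infinitesimal automorphisms of $(H,Q)$ is graded by
\[
\fg_j:=\{z\in\fg : z(H^{p,q})\subset H^{p+j,q-j}\}.
\]
Set $\fg_-:=\bigoplus_{j<0}\fg_j$. The map $z\mapsto \exp(z)\cdot F_0$ identifies $\fg_-$ with a Zariski open neighborhood of $F_0$ in $\check D$. As $D$ is open in $\check D$, every germ $\Phi\colon(\C^N,0)\to (D,F_0)$ is uniquely of the form $\Phi=\gamma\cdot F_0$, with $\gamma$ taking values in $\exp\fg_-$ and $\gamma(0)=1$. It is a \emph{period map} if it satisfies Griffiths' transversality, that is, if $\gamma^{-1}d\gamma$ takes values in $\fg_{-1}$. This makes sense for formal as well as for convergent power series.

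\begin{proposition}\label{prop:X}
Let $X$ denote the $\fg_{-1}$-component of $\log\gamma$. Then $\Phi\mapsto X$ is a bijection between formal period maps $(\C^N,0)\to(D,F_0)$ and formal maps $X\colon(\C^N,0)\to(\fg_{-1},0)$ satisfying
\begin{equation}\label{eq:G}
dX\wedge dX=0 .
\end{equation}
The map $\Phi$ converges if and only if $X$ does, and their $r$-jets determine each other.
\end{proposition}

\begin{proof}
The $\fg_{-1}$-component of $\gamma^{-1}d\gamma$ is $dX$. For a period map we therefore have $\gamma^{-1}d\gamma=dX$, and \eqref{eq:G} is the Maurer--Cartan equation. Conversely, if \eqref{eq:G} holds, the linear system $d\gamma=\gamma\,dX$, $\gamma(0)=1$, is completely integrable. Its unique solution takes values in $\exp\fg_-$ and converges if $X$ does. Its $r$-jet is computed recursively from that of $X$.
\end{proof}

Equation \eqref{eq:G} says that the partial derivatives of $X$ commute.

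\begin{definition}
An \emph{infinitesimal variation of order $r$} is a polynomial map $\xi\colon(\C^N,0)\to(\fg_{-1},0)$ of degree at most $r$ such that the coefficients of $d\xi\wedge d\xi$ have no terms of degree less than $r$. It is \emph{formally integrable} if it is the $r$-jet of a formal solution of \eqref{eq:G}, and \emph{integrable} if it is the $r$-jet of a convergent one.
\end{definition}

The infinitesimal variations of order $r$ form an affine variety $J_r(N,D)$.

\begin{example}\label{ex:easy}
An infinitesimal variation $\xi$ of order one is itself a solution of \eqref{eq:G}. Its period map $\exp(\xi)\cdot F_0$ is algebraic. If $N=1$, or if $k=1$, then \eqref{eq:G} is vacuous and all infinitesimal variations are integrable.
\end{example}

We will repeatedly use that equations such as \eqref{eq:G} are invariant under changes of coordinates in the source, and that a change of coordinates whose $3$-jet is the identity does not affect $3$-jets.

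\section{Bilinear systems}\label{sec:bilinear}

By an \emph{algebraic system of order $\rho$} we mean finitely many polynomial equations
\begin{equation}\label{eq:pde}
\Sigma_\nu\bigl(x,(\partial^\alpha f)_{|\alpha|\le\rho}\bigr)=0
\end{equation}
for a vector $f$ of power series in $x=(x_1,\dots,x_n)$. We always assume $n\geq2$, which can be arranged by adding a variable and requiring $f$ not to depend on it. In this section we rewrite such a system, in two steps, in a form that resembles \eqref{eq:G}.

\begin{definition}
An \emph{affine Pfaffian system} is a finite set of equations
\begin{equation}\label{eq:pfaff}
\sum_{i=0}^m\sum_{j=1}^m c^\nu_{ij}\,y_i\,dy_j=0,\qquad c^\nu_{ij}\in\C,
\end{equation}
for power series $y_1,\dots,y_m$ in $x$, where $y_0:=1$ and $y_i=x_i$ for $1\le i\le n$.
\end{definition}

\begin{lemma}\label{lem:pfaff}
Given an algebraic system of order $\rho$, there is an affine Pfaffian system and a list $y(f)$ of monomials in $x$ and the $\partial^\alpha f$, $|\alpha|\le\rho$, with the following property. For every $(\rho+3)$-jet $\sigma$, the map $f\mapsto y(f)$ is a bijection from the solutions of \eqref{eq:pde} with jet $\sigma$ to the solutions of \eqref{eq:pfaff} with the same $3$-jet as $y(\sigma)$. This holds for formal and for convergent solutions.
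\end{lemma}

\begin{proof}
Introduce symbols $f_\alpha$, $|\alpha|\le\rho$, and let $d\geq1$ bound the degrees of the $\Sigma_\nu$. Take one unknown $[\mu]$ for each monomial $\mu$ of degree $1,\dots,d$ in the $x_i$ and the entries of the $f_\alpha$, beginning with $x_1,\dots,x_n$. Each $\Sigma_\nu$ becomes an affine function of these unknowns. Impose
\begin{gather*}
d[\mu\mu']=[\mu]\,d[\mu']+[\mu']\,d[\mu]\qquad(\deg\mu\mu'\le d),\\
df_\alpha=\sum_i f_{\alpha+e_i}\,dx_i\quad(|\alpha|<\rho),\qquad\qquad \Sigma_\nu\,dx_1=0 .
\end{gather*}
The identity $[\mu\mu']=[\mu][\mu']$ holds at the origin by the choice of jet, so it holds identically by the first group of equations. The remaining equations then say that $f_\alpha=\partial^\alpha f_0$ and that $f_0$ solves \eqref{eq:pde}. Finally, the $(\rho+3)$-jet of $f$ and the $3$-jet of $y(f)$ determine each other.
\end{proof}

\begin{definition}
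Let $\beta\colon V\times U\to Z$ be a bilinear map of finite-dimensional vector spaces. The associated \emph{bilinear system}, for power series $u$, $v$ with values in $U$, $V$ and vanishing at the origin, is the equation of $Z$-valued two-forms
\begin{equation}\label{eq:bil}
\beta(dv\wedge du)=0 .
\end{equation}
\end{definition}

To \eqref{eq:pfaff} we attach the bilinear system in $n+1$ variables $(x,s)$ with unknowns $u=(p_0,\dots,p_m)$ and $v=\bigl(q_1,\dots,q_m,(w_{ij})_{1\le i\le j\le m}\bigr)$ given by
\begin{align}
\sum_{i,j} c^\nu_{ij}\,dp_i\wedge dq_j&=0,\label{eq:a}\\
dp_i\wedge dq_j+dp_j\wedge dq_i&=dp_0\wedge dw_{ij},\qquad 1\le i\le j\le m.\label{eq:b}
\end{align}
For any $y(x)$ with $y_i=x_i$, $1\le i\le n$, let $(u^y,v^y)$ be defined by
\[
p_i=s\,y_i,\qquad q_j=y_j-y_j(0),\qquad w_{ij}=y_iy_j-y_i(0)y_j(0).
\]
In particular $p_0=s$. The $3$-jet of $(u^y,v^y)$ depends polynomially on that of $y$.

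\begin{proposition}\label{prop:bil}
A $3$-jet $\eta$ extends to a formal solution of \eqref{eq:pfaff} if and only if the $3$-jet of $(u^\eta,v^\eta)$ extends to a formal solution of \eqref{eq:a}--\eqref{eq:b}. The same is true for convergent solutions.
\end{proposition}

\begin{proof}
The pair $(u^y,v^y)$ always satisfies \eqref{eq:b}, and the left side of \eqref{eq:a} equals $d\bigl(s\sum c^\nu_{ij}y_i\,dy_j\bigr)$. This proves one implication.

Suppose that $(u,v)$ is a solution with the $3$-jet of $(u^\eta,v^\eta)$. After a change of coordinates whose $3$-jet is the identity, we have $p_0=s$ and $q_i=x_i$ for $i\le n$. Let $d_x$ be the differential in the variables $x$. Reading \eqref{eq:b} modulo $ds$ gives
\[
d_xp_i\wedge d_xq_j+d_xp_j\wedge d_xq_i=0,\qquad 1\le i,j\le m .
\]
The cases $(1,1)$ and $(2,2)$ show that $p_1$ depends only on $(x_1,s)$, and $p_2$ only on $(x_2,s)$. The case $(1,2)$ gives $\partial p_1/\partial x_1=\partial p_2/\partial x_2$, so this common value is a function $\lambda(s)$. By the cases $(i,1)$ and $(i,2)$, the form $d_xp_i-\lambda\,d_xq_i$ has zero product with $dx_1$ and with $dx_2$, hence it vanishes. Setting $y_i:=q_i+\eta_i(0)$, we obtain
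\[
p_i=\lambda(s)\,y_i+\mu_i(s),\qquad 1\le i\le m.
\]
The prescribed jet of $p_1$ gives $\lambda\equiv s \bmod s^2$, and the prescribed jets of $p_i$ and $q_i$ along $x=0$ then give $\mu_i\equiv0\bmod s^2$. Thus $p_i\equiv s\,y_i \bmod s^2$ for $0\le i\le m$. Contracting \eqref{eq:a} with $\partial/\partial s$ and restricting to $s=0$, we find that $y(x,0)$ solves \eqref{eq:pfaff}. Its $3$-jet is $\eta$, and it converges if $(u,v)$ does.
\end{proof}

\section{Rigidity}\label{sec:rigid}

Fix $\beta\colon V\times U\to Z$. We will construct subspaces $\fa\subset\fc\subset\fg_{-1}$ such that the bracket on $\fc$ remembers $\beta$, and such that a solution of \eqref{eq:G} which contains the directions $\fa$ cannot leave $\fc$.

Let $L:=L_0\oplus L_1\oplus L_2$, where
\[
L_0:=\C\epsilon,\qquad L_1:=U\oplus\C\epsilon',\qquad L_2:=Z\oplus V .
\]
We regard $U$ and $V$ as subspaces of $\End L$. An element $u\in U$ sends $\epsilon$ to $u$ and kills $L_1\oplus L_2$. An element $v\in V$ sends $u\in U$ to $\beta(v,u)$, sends $\epsilon'$ to $v$, and kills $L_0\oplus L_2$. All products of two such operators vanish, except for $vu$, which sends $\epsilon$ to $\beta(v,u)$. Thus $\cA:=\C\oplus U$ and $\cB:=\C\oplus V$ are subalgebras of $\End L$. We denote commutants by a prime. The next lemma is the classical double centralizer property of a generator.

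\begin{lemma}\label{lem:double}
$\cA''=\cA$ and $\cB''=\cB$.
\end{lemma}

\begin{proof}
The free module $\cA\epsilon$ is a direct summand of the $\cA$-module $L$, with complement $\C\epsilon'\oplus L_2$. For $l\in L$, let $\phi_l\in\cA'$ send $\epsilon$ to $l$ and kill the complement. If $T\in\cA''$ and $\lambda\epsilon$ is the component of $T\epsilon$ in $\cA\epsilon$, then $Tl=\phi_l(T\epsilon)=\lambda l$. Hence $T=\lambda$. For $\cB$, use the summand $\cB\epsilon'$, with complement $L_0\oplus U\oplus Z$.
\end{proof}

Let $\E:=\End\C^3$ and $A:=\C^3\otimes\C^3\otimes L$. Define six subalgebras of $\End A$:
\begin{align*}
R_1=R_3&:=\E\otimes1\otimes\cA, & R_2&:=1\otimes\E\otimes\cA',\\
R_4=R_6&:=1\otimes\E\otimes\cB, & R_5&:=\E\otimes1\otimes\cB'.
\end{align*}
Set $R_3^0:=\E\otimes1\otimes1$, $R_4^0:=1\otimes\E\otimes1$, and $R_i^0:=R_i$ for $i\ne3,4$.

An \emph{edge} is one of the five sets $\{i,i+1\}\subset\{1,\dots,6\}$, and $e_0:=\{3,4\}$. Put
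\[
I_{e_0}:=\E\otimes\E\otimes\Hom(L_0,L_2)\subset\End A,\qquad I_e:=0\quad(e\ne e_0),
\]
where the elements of $\Hom(L_0,L_2)$ are extended by zero on $L_1\oplus L_2$. By Lemma~\ref{lem:double}, if $\{i,j\}$ is an edge other than $e_0$, then each of $R_i$, $R_j$ is the commutant of the other. For $e_0$ we have
\begin{equation}\label{eq:corner}
[R_3,R_4]\subset I_{e_0},\qquad I_{e_0}\cdot(\E\otimes1\otimes U)=I_{e_0}\cdot(1\otimes\E\otimes V)=0 .
\end{equation}
In particular $I_{e_0}R_i\subset I_{e_0}$ for $i=3,4$.

From now on we assume that $k\geq2$ and
\begin{equation}\label{eq:large}
h^{k,0},\ h^{k-1,1},\ h^{k-2,2}\ \geq\ 12\dim A+9 .
\end{equation}
Let $A_0:=\C^3$, let $B_1,\dots,B_6$ and the five spaces $C_e$ be copies of $A$, and let $B_0$ be a vector space whose dimension will be chosen presently. Define $M:=M_0\oplus M_1\oplus M_2$ by
\[
M_0:=A_0\oplus A,\qquad M_1:=B_0\oplus B_1\oplus\dots\oplus B_6,\qquad M_2:=\bigoplus_e C_e .
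\]
We give $M_j$ the type $(k-j,j)$ and its dual $M_j^*$ the type $(j,k-j)$.

One more summand is needed for reasons of parity. If $k=2$ and $h^{1,1}$ is odd, let $\fs\subset\E$ be the space of symmetric matrices, and let $P$ be the graded quadratic space with $P^{2,0}:=\fs$, $P^{0,2}:=\fs^*$, and $P^{1,1}:=\E$ with the form $\tr(gg')$. In all other cases set $\fs:=0$ and $P:=0$.

A graded complex vector space with a nondegenerate $(-1)^k$-symmetric form, pairing types $(p,q)$ and $(q,p)$, is determined by the dimensions of its pieces. Hence \eqref{eq:large} allows us to choose $\dim B_0$ and an isomorphism
\begin{equation}\label{eq:H}
H\cong(M\oplus M^*)\perp P\perp H_\circ,\qquad H_\circ^{k-1,1}=0,
\end{equation}
where $M$ and $M^*$ are isotropic and dual to each other. Indeed, the part of type $(k-1,1)$ in $M\oplus M^*$ is $M_1\oplus M_1^*$ if $k=2$, it is $M_1\oplus M_2^*$ if $k=3$, and it is $M_1$ if $k\ge4$. No compatibility with the real structure is required. Note that $(M\oplus P)^\perp=M\oplus H_\circ$.

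We embed
\[
\fr:=R_1\oplus\dots\oplus R_6\oplus\Hom(A_0,B_0)\oplus\fs
\]
in $\fg_{-1}$ as follows. An element $a\in R_i$ acts on $M$ by $a\colon A\to B_i$ and by $a\colon B_j\to C_{\{i,j\}}$ for each edge $\{i,j\}$, and it kills the other summands of $M$. An element of $\Hom(A_0,B_0)$ acts on $A_0$ and kills the other summands. These operators act on $M^*$ by minus their transposes, and by zero on $P\oplus H_\circ$. An element $a\in\fs$ kills $P^\perp$, and acts on $P$ as the unique skew-adjoint operator of degree $-1$ which sends $g\in P^{2,0}$ to $ag\in P^{1,1}$.

For symmetric matrices we have $\tr(aga'g')=\tr(a'gag')$, so the elements of $\fs$ commute. Thus $\fs$ and $\Hom(A_0,B_0)$ commute with all of $\fr$. If $a,a'\in\fr$ have components $a_i,a_i'\in R_i$, then $[a,a']$ is determined by its blocks $A\to C_e$, which are
\begin{equation}\label{eq:bracket}
[a_i,a'_j]+[a_j,a'_i],\qquad e=\{i,j\}.
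\end{equation}
Consequently the subspace
\[
\fa:=R_1^0\oplus\dots\oplus R_6^0\oplus\Hom(A_0,B_0)\oplus\fs
\]
commutes with $\fr$.

For $z\in\fg_{-1}$, let $z_i\in\End A$ be its block $A\to B_i$, and let $z_{e,i}\in\End A$ be its block $B_i\to C_e$, for $1\le i\le6$. Set
\[
\tilde z_{e,i}:=\begin{cases} z_{e,i}-z_j&\text{if }e=\{i,j\},\\ z_{e,i}&\text{if }i\notin e.\end{cases}
\]

\begin{definition}\label{def:c}
Let $\fc$ be the space of all $z\in\fg_{-1}$ such that
\begin{enumerate}
\item $z(M_0\oplus M_1)\subset M\oplus H_\circ$;
\item $z(A_0)\subset B_0$ and $z(B_0)\subset H_\circ$;
\item $z_i\in R_i$ and $\tilde z_{e,i}R_i\subset I_e$, for all $i$ and $e$.
\end{enumerate}
Let $\fw$ be the space of all $w\in\fg_{-2}$ such that $w(A_0)\subset H_\circ$, $w(A)\subset M_2\oplus H_\circ$, and the block $A\to C_e$ of $w$ lies in $I_e$ for every $e$.
\end{definition}

Clearly $\fr\subset\fc$.

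\begin{lemma}\label{lem:central}
We have $[\fc,\fc]\subset\fw$. Conversely, if $z\in\fg_{-1}$ and $[\fa,z]\subset\fw$, then $z\in\fc$.
\end{lemma}

\begin{proof}
Let $z,z'\in\fc$. By (1) and \eqref{eq:H} both map $M_0$ to $M_1$. By (1) and (2), $[z,z']$ then maps $A_0$ to $H_\circ$ and $A$ to $M_2\oplus H_\circ$, and its block $A\to C_e$ is $\sum_l (z_{e,l}z'_l-z'_{e,l}z_l)$. By (3), for $e=\{i,j\}$ this is congruent modulo $I_e$ to $[z_i,z'_j]+[z_j,z'_i]$, which lies in $I_e$.

Now suppose that $[\fa,z]\subset\fw$. For $a\in\fa$, $m\in M_0$ and $n\in M\oplus P$ we have $Q([a,z]m,n)=0$, that is,
\begin{equation}\label{eq:form}
Q(zm,an)+Q(zam,n)=0 .
\end{equation}
Hence $zm$ is orthogonal to $a(M\oplus P)$ whenever $am=0$.

We claim that $z(M_0)$ is orthogonal to $M\oplus P$. For reasons of degree it suffices to consider $M_1$, $M_2$ and $P^{1,1}$. Let $i$ be odd, and let $y=b\otimes b'\otimes l$ lie in $B_i$, or in $C_e$ with $i\in e$. For every nonzero $c\in\C^3$, the vector $y$ lies in $a(M)$, where $a=bc^{t}\otimes1\otimes1\in R_i^0$. The kernels of these operators on $M_0$ span $M_0$ as $c$ varies. So $Q(zM_0,y)=0$. The same argument applies to even $i$, using the second factor $\C^3$, and to $y\in B_0$, using $a=yc^t\in\Hom(A_0,B_0)$. Finally, $P^{1,1}$ is spanned by $\fs(P^{2,0})$, and $\fs$ kills $M_0$. This proves the claim. Since $M_1$ is spanned by $\fa(M_0)$, equation \eqref{eq:form} now shows that $z(M_1)$ is also orthogonal to $M\oplus P$. This is (1).

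Next consider $[a,z]$ on $A_0$. Taking $a\in\Hom(A_0,B_0)$ gives $z(B_0)\subset H_\circ$. Taking $a=1\in R_i^0$ shows that $z(A_0)$ has no component in $B_j$ when $\{i,j\}$ is an edge. This is (2).

Lastly, for $a\in R_i^0$ the block $A\to C_e$ of $[a,z]$ gives
\begin{equation}\label{eq:blocks}
az_j-z_{e,i}\,a\in I_e\quad\text{if }e=\{i,j\},\qquad\quad z_{e,i}\,a\in I_e\quad\text{if }i\notin e .
\end{equation}
With $a=1$ we get $\tilde z_{e,i}\in I_e$. This yields $\tilde z_{e,i}R_i\subset I_e$ if $e\ne e_0$, and also, by \eqref{eq:corner}, if $i\in e=e_0$. If $i\notin e=e_0$, it follows from \eqref{eq:blocks} because $R_i^0=R_i$. Moreover, every $j$ lies on an edge $\{i,j\}$ with $i\neq 3,4$. For that edge, \eqref{eq:blocks} says that $z_j$ commutes with $R_i$, so $z_j\in R_j$. This is (3).
\end{proof}

The factors $\C^3$ were introduced mainly for the sake of the following vanishing statement.

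\begin{lemma}\label{lem:five}
Let $S\colon\fa^5\to\fg_{-2}/\fw$ be a symmetric multilinear map such that $S(a_1,\dots,a_5)$ always lies in the image of $[a_1,\fg_{-1}]$. Then $S=0$.
\end{lemma}

\begin{proof}
Fix a homogeneous basis of $L$. It decomposes each copy of $A$ in $M$, and each $C_e^*$, into subspaces isomorphic to $\C^3\otimes\C^3$. Call these subspaces, together with $A_0$, $B_0$ and $P^{2,0}$, \emph{cells}. By Definition~\ref{def:c}, the space $\fw$ is defined by conditions $Q(wK,K')=0$, for certain pairs of cells $K\subset M_0$ and $K'$. Fix such a pair. If some $a_i$ kills both $m\in K$ and $n\in K'$, then $Q([a_i,z]m,n)=0$ for all $z$, and so, by the symmetry of $S$,
\begin{equation}\label{eq:coeff}
Q\bigl(S(a_1,\dots,a_5)\,m,n\bigr)=0 .
\end{equation}

The space $\fa$ is spanned by elements of three kinds:
\begin{itemize}
\item $bc^t\otimes1\otimes\lambda\in R_i^0$ with $i$ odd, and $yc^t\in\Hom(A_0,B_0)$;
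\item $1\otimes bc^t\otimes\lambda\in R_i^0$ with $i$ even;
\item $cc^t\in\fs$.
\end{itemize}
Here $b,c\in\C^3$. It suffices to prove \eqref{eq:coeff} when the $a_i$ are of these kinds. By continuity we may assume that any three or fewer of the vectors $c$ are linearly independent, and likewise for the vectors $b$.

Consider at most three of the $a_i$, all of the first kind or all of the second. Then every cell has a basis each member of which is killed by all of them, with at most one exception. To obtain it, use in the appropriate factor $\C^3$ the basis dual to a basis containing their vectors $c$; for a cell in $C_e^*$ use the vectors $b$ instead. A cell without that factor is killed by all of them.

Suppose that $K'\ne P^{2,0}$. An element of the third kind kills $K$ and $K'$, so we may assume that there is none. Then three of the $a_i$ are of the same kind. If $m$ and $n$ belong to the bases just described, one of these three kills both, and \eqref{eq:coeff} follows.

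Suppose that $K'=P^{2,0}$. Among the $a_i$ there are two of the first kind, two of the second kind, or three of the third. In the first two cases both elements kill $K'$, and each basis vector of $K$ is killed by one of them. In the last case the three elements $c_ic_i^t$ kill $K$. If $p_1,p_2,p_3$ is the basis dual to the $c_i$, then $K'$ is spanned by the matrices $p_jp_l^t+p_lp_j^t$, and such a matrix is killed by $c_ic_i^t$ for $i\ne j,l$. Again \eqref{eq:coeff} follows.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $X\colon(\C^N,0)\to(\fg_{-1},0)$ be a formal solution of \eqref{eq:G}. Suppose that the $3$-jet of $X$ takes values in $\fc$, and that the image of its linear part contains $\fa$. Then $X$ takes values in $\fc$.
\end{proposition}

\begin{proof}
Let $\theta$ be the linear part of $X$. Identify $\fa$ with a subspace of $\C^N$ on which $\theta$ is the identity. Choose a complement of $\fc$ in $\fg_{-1}$, and write $X=X'+X''$ with $X'$ in $\fc$ and $X''$ in the complement. Suppose that $X''\ne0$, and let $z$ be its lowest homogeneous part. It has degree $d\geq4$.

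Since $[\fc,\fc]\subset\fw$, the terms of \eqref{eq:G} which involve only $X'$ vanish modulo $\fw$. The terms of degree $d-1$ therefore give
\[
[\theta(p),\partial_qz]\equiv[\theta(q),\partial_pz]\pmod\fw,\qquad p,q\in\C^N .
\]
It follows that
\[
S(p_0,\dots,p_d):=[\theta(p_0),\partial_{p_1}\cdots\partial_{p_d}z]\in\fg_{-2}/\fw
\]
is symmetric in its $d+1\geq5$ arguments. By Lemma~\ref{lem:five}, it vanishes whenever at least five of them lie in $\fa$.

Assume, for some $1\le j\le5$, that $S$ vanishes whenever at least $j$ arguments lie in $\fa$. Let at least $j-1$ of $p_1,\dots,p_d$ lie in $\fa$. Then $[\fa,\partial_{p_1}\cdots\partial_{p_d}z]\subset\fw$, so this derivative lies in $\fc$ by Lemma~\ref{lem:central}. As it also lies in the complement, it is zero. By symmetry, and because $j-1\le d$, the map $S$ then vanishes whenever at least $j-1$ arguments lie in $\fa$. Descending to $j=1$, we conclude that all derivatives of $z$ of order $d$ vanish. This is a contradiction.
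\end{proof}

\section{Universality}\label{sec:univ}

We keep the notation of \S\ref{sec:rigid}, and let $E_{11}\in\E$ be the first matrix unit. Given power series $u(x)$, $v(x)$ with values in $U$, $V$ and vanishing at the origin, define
\begin{equation}\label{eq:model}
X^{u,v}(t,x):=t+E_{11}\otimes1\otimes u(x)+1\otimes E_{11}\otimes v(x),\qquad t\in\fa,
\end{equation}
where the second term is taken in $R_3$ and the third in $R_4$. This map has values in $\fr$.

\begin{proposition}\label{prop:retract}
The $3$-jet of $(u,v)$ extends to a formal solution of \eqref{eq:bil} if and only if the $3$-jet of $X^{u,v}$ extends to a formal solution of \eqref{eq:G}. The same is true for convergent solutions.
\end{proposition}

\begin{proof}
Since $\fa$ commutes with $\fr$, formula \eqref{eq:bracket} shows that $dX^{u,v}\wedge dX^{u,v}$ is determined by its block $A\to C_{e_0}$, which is $E_{11}\otimes E_{11}\otimes(dv\wedge du)$. Here $dv\wedge du$ sends $\epsilon$ to $\beta(dv\wedge du)$ and kills $L_1\oplus L_2$. Thus $X^{u,v}$ solves \eqref{eq:G} if $(u,v)$ solves \eqref{eq:bil}.

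Conversely, let $X$ be a solution of \eqref{eq:G} with the same $3$-jet as $X^{u,v}$. By Proposition~\ref{prop:rigid} it takes values in $\fc$, so its block $X_i$ takes values in $R_i$. Let $\pi_i\colon R_i\to R_i^0$ be the identity for $i\ne3,4$, and the projection with kernel $\E\otimes1\otimes U$, respectively $1\otimes\E\otimes V$, for $i=3,4$. The function $\pi_i(X_i)$ has the same $3$-jet as the component $t_i\in R_i^0$ of $t$. After a change of coordinates whose $3$-jet is the identity, we may assume that $\pi_i(X_i)=t_i$ for all $i$.

Now restrict to $t=0$. There we have $X_i=0$ for $i\neq3,4$, while $X_3$ lies in $\E\otimes1\otimes U$ and $X_4$ in $1\otimes\E\otimes V$. The block $A\to C_{e_0}$ of \eqref{eq:G} becomes
\[
d\bigl(X_4+\tilde X_{e_0,3}\bigr)\wedge dX_3+d\bigl(X_3+\tilde X_{e_0,4}\bigr)\wedge dX_4=0 .
\]
The two blocks $\tilde X_{e_0,i}$ take values in $I_{e_0}$, so they contribute nothing, by \eqref{eq:corner}. Also $dX_3\wedge dX_4=0$, because $UV=0$ in $\End L$. Hence $dX_4\wedge dX_3=0$. Let $\hat u$ and $\hat v$ be the coefficients of $E_{11}$ in $X_3$ and $X_4$. Taking the coefficient of $E_{11}\otimes E_{11}$ and applying it to $\epsilon$, we obtain $\beta(d\hat v\wedge d\hat u)=0$. The pair $(\hat u,\hat v)$ has the same $3$-jet as $(u,v)$, and it converges if $X$ does.
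\end{proof}

We can now prove the main result.

\begin{theorem}\label{th:main}
For every algebraic system $\Sigma$ of order $\rho$ there is an integer $h_\Sigma$ with the following property. Let $D$ be a classifying space of weight $k\geq2$ with
\[
h^{k,0},\ h^{k-1,1},\ h^{k-2,2}\ \geq\ h_\Sigma .
\]
Then there are an integer $N$ and a polynomial map $\sigma\mapsto\xi(\sigma)$, from the $(\rho+3)$-jets of the unknown of $\Sigma$ to the $3$-jets of immersions $(\C^N,0)\to(\fg_{-1},0)$, such that:
\begin{itemize}
\item $\sigma$ extends to a formal solution of $\Sigma$ if and only if $\xi(\sigma)$ is a formally integrable infinitesimal variation;
\item $\sigma$ extends to a convergent solution of $\Sigma$ if and only if $\xi(\sigma)$ is an integrable infinitesimal variation.
\end{itemize}
If $\Sigma$ has rational coefficients, then so does $\xi$, in suitable bases.
\end{theorem}

\begin{proof}
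Replace $\Sigma$ by the affine Pfaffian system of Lemma~\ref{lem:pfaff}, and let $\beta$ be the bilinear map defining \eqref{eq:a}--\eqref{eq:b}. Let $h_\Sigma$ be the right side of \eqref{eq:large}. To a vector of power series $f$ we attach successively $y=y(f)$, the pair $(u^y,v^y)$, and the map $X^f:=X^{u^y,v^y}$ of \eqref{eq:model}, which depends on $N=\dim\fa+n+1$ variables $(t,x,s)$. Let $\xi(\sigma)$ be the $3$-jet of $X^\sigma$. The two equivalences follow from Lemma~\ref{lem:pfaff} and Propositions~\ref{prop:bil} and~\ref{prop:retract}.

The variables $t$, $x_i=q_i$ and $s=p_0$ are recovered from $X^f$ by a linear map, so $X^f$ is an immersion. If $\Sigma$ is defined over $\Q$, then so are $\beta$, the algebras $R_i$, and their action on $M\oplus M^*\oplus P$. This proves the last assertion.
\end{proof}

\begin{remark}\label{rem:approx}
Suppose that $f$ solves $\Sigma$ modulo terms of degree at least $r$. Then $y(f)$ solves \eqref{eq:pfaff} to the same order. By the first paragraphs of the proofs of Propositions~\ref{prop:bil} and~\ref{prop:retract}, the $r$-jet of $X^f$ is then an infinitesimal variation of order $r$.
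\end{remark}

\section{Divergence and undecidability}\label{sec:appl}

We now apply the results of \S\ref{sec:univ} to particular equations. We say that a statement holds for \emph{all large} $D$ if it holds whenever $k\geq2$ and $h^{k,0}$, $h^{k-1,1}$, $h^{k-2,2}$ exceed some constant. The first application shows that Artin approximation fails for variations of Hodge structure.

\begin{corollary}\label{cor:euler}
Let $k\geq2$ and $h^{k,0},h^{k-1,1},h^{k-2,2}\geq3573$. There is a formal period map into $D$, which is an immersion, whose $3$-jet is not the $3$-jet of any convergent period map.
\end{corollary}

\begin{proof}
Take $n=2$, $m=4$ and the affine Pfaffian system
\[
dy_3=2y_1\,dy_1,\qquad y_3\,dy_4=(y_4-y_1)\,dy_1 .
\]
If $y_3(0)=0$, then $y_3=x_1^2$, and $y_4$ is a series in $x_1$ satisfying Euler's equation $x_1^2y_4'=y_4-x_1$. Its only solution is the divergent series $\sum_{j\geq1}(j-1)!\,x_1^j$. Apply Propositions~\ref{prop:bil}, \ref{prop:retract} and~\ref{prop:X} to the $3$-jet of this solution. We have $\dim U=5$, $\dim V=14$ and $\dim Z=12$. Hence $\dim A=9\cdot33$, and the right side of \eqref{eq:large} is $3573$.
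\end{proof}

The equations used in the next proposition go back to Denef and Lipshitz \cite{DL}. We write $\N=\{0,1,2,\dots\}$.

\begin{proposition}\label{prop:family}
Let $G\in\Q[\tau,a_1,\dots,a_n]$, with $n\geq2$. For all large $D$ there are an integer $N$ and a polynomial map $\xi\colon\C\to J_3(N,D)$, with rational coefficients in suitable bases, such that:
\begin{enumerate}
\item $\xi(\tau)$ is formally integrable if and only if $G(\tau,a)\ne0$ for all $a\in\N^n$;
\item $\xi(\tau)$ is integrable if and only if there is $c>0$ with $|G(\tau,a)|\geq c^{1+|a|}$ for all $a\in\N^n$;
\item if $r\geq 3$ and $G(\tau,a)\ne0$ for $|a|<r$, then $\xi(\tau)$ extends to an infinitesimal variation of order $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho\geq1$ bound the degree of $G$. Set $\nu:=\rho+4$ and $\vartheta_i:=x_i\,\partial/\partial x_i-\nu$. Consider the system of order $\rho$, with unknowns $(\tau,f)$,
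\[
\frac{\partial\tau}{\partial x_i}=0,\qquad \prod_{i=1}^n(1-x_i)\cdot G(\tau,\vartheta_1,\dots,\vartheta_n)f=(x_1\cdots x_n)^\nu .
\]
Let $\xi(\tau)$ be the jet attached by Theorem~\ref{th:main} to the constant $(\tau,0)$. It lies in $J_3(N,D)$ by Remark~\ref{rem:approx}.

In any solution, the coefficient of $(x_1\cdots x_n)^\nu x^a$ in $f$, multiplied by $G(\tau,a)$, equals $1$. This shows that the conditions in (1) and (2) are necessary. They are sufficient, because
\[
f=(x_1\cdots x_n)^\nu\sum_{a\in\N^n}\frac{x^a}{G(\tau,a)}
\]
is then a solution with vanishing $(\rho+3)$-jet. For (3), restrict the sum to $|a|<r$ and use Remark~\ref{rem:approx}.
\end{proof}

\begin{corollary}\label{cor:wild}
For all large $D$ there is an integer $N$ such that:
\begin{enumerate}
\item for every $r\geq3$, some element of $J_3(N,D)$ extends to order $r$ but is not formally integrable;
\item neither the integrable nor the formally integrable elements of $J_3(N,D)$ form a set definable in an o-minimal expansion of the real field. In particular, neither set is constructible.
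\end{enumerate}
\end{corollary}

\begin{proof}
Take $G=(a_1+1)-\tau(a_2+1)$. Then $\xi(\tau)$ is formally integrable exactly when $\tau$ is not a positive rational number. The value $\tau=r+1$ proves (1). If $\tau$ is a real quadratic irrational, then $\xi(\tau)$ is integrable, by Liouville's inequality. Thus the inverse image in $\R_{>0}$ of either set is dense and has dense complement. It is therefore not a finite union of points and intervals.
\end{proof}

\begin{corollary}\label{cor:undec}
For all large $D$ there are an integer $N$ and a basis of $\fg_{-1}$ such that no algorithm decides whether an element of $J_3(N,D)$ with rational coefficients is integrable. The same is true of formal integrability.
\end{corollary}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there is a polynomial $G$ with integer coefficients such that the set of $\tau\in\N$ for which $G(\tau,\cdot)$ has a zero in $\N^n$ is not recursive. For $\tau\in\N$ the values of $G$ are integers, so the conditions in parts (1) and (2) of Proposition~\ref{prop:family} are both equivalent to the absence of such a zero.
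\end{proof}

Finally, in contrast with Example~\ref{ex:easy}, an integrable jet need not have an algebraic integral.

\begin{corollary}
For all large $D$ there is an integrable infinitesimal variation of order three, with injective linear part, such that no period map extending it has its image in an algebraic subvariety of $\check D$ of the same dimension.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} to the system $\partial f/\partial x_1=f$, $\partial f/\partial x_2=0$, and to the jet $\sigma$ of $e^{x_1}$. Let $\ell\colon\fg_{-1}\to\C^N$ be a linear map with $\ell\circ X^\sigma=\mathrm{id}$. Suppose that $\Phi$ extends $\xi(\sigma)$ and has its image in an algebraic variety of dimension $N$. Without changing the $3$-jet, we may reparametrize $\Phi$ so that the associated map $X$ satisfies $\ell\circ X=\mathrm{id}$. Since $X$ is a polynomial function of $\Phi$ in the chart $\fg_-$, it is then given by algebraic power series.

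The proofs of Propositions~\ref{prop:retract} and~\ref{prop:bil} recover a solution $f$ from $X$ by affine maps, restriction to linear subspaces, composition, and the inverse function theorem. All of these preserve algebraic power series. So $f$ is algebraic. But the only solution with jet $\sigma$ is $e^{x_1}$.
\end{proof}

\end{document}
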